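# The sharp regularity threshold for almost sure scattering of energy critical waves with decaying data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how rough random initial data can be if the defocusing cubic wave equation on $\mathbb R^4$ is to scatter almost surely. For large non-radial data with polynomial spatial decay, we show that the threshold for scattering in the energy space is $s=1/3$, for both the microlocal and the Wiener randomization. In the microlocal case, a weight $\langle x\rangle^{1/3}$ suffices. Scattering in a weaker topology persists for all $s>1/4$, even though the energy of the nonlinear component can then be unbounded. For $0<s<1/12$, we construct data whose solutions are almost surely global and almost surely unbounded in $H^s\times H^{s-1}$. Hence the range $s>0$, which is known for radial data, does not extend to general data.

## 1. Introduction

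This paper concerns the long-time behaviour of real-valued solutions of
$$\Box u:=-\partial_t^2u+\Delta u=u^3,\qquad (t,x)\in\mathbb R\times\mathbb R^4. \tag{1.1}$$
The conserved energy
$$E[u]=\int_{\mathbb R^4}\tfrac12|\nabla_{t,x}u|^2+\tfrac14u^4\,dx$$
is invariant under the scaling of the equation. Solutions of finite energy are described by a classical theorem.

**Theorem 1.1** (see [SS, BG]). *Every pair $(u_0,u_1)\in\dot H^1\times L^2$ generates a unique global solution $u\in L^3_tL^6_x$ of (1.1). As $t\to\pm\infty$, it approaches a free wave in the energy norm.*

In $H^s\times H^{s-1}$ with $0<s<1$, the equation is ill-posed [CCT]. We want to know for which $s$ the conclusion of Theorem 1.1 survives when the rough part of the data is random.

### 1.1 The random data Cauchy problem

Fix an even function $0\le\varphi\in C_c^\infty([-\frac58,\frac58]^4)$ whose translates $\varphi_l=\varphi(\cdot-l)$, $l\in\mathbb Z^4$, sum to one. Let $P_k$ be the Fourier multiplier with symbol $\varphi_k$.

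**Definition 1.2.** The *Wiener randomization* [BOP15, LM] and the *microlocal randomization* [Br21] of $f$ are, respectively,
$$f^\omega=\sum_{k\in\mathbb Z^4}X_kP_kf\qquad\text{and}\qquad f^\omega=\sum_{k,l\in\mathbb Z^4}X_{k,l}P_k(\varphi_lf).$$
The coefficients are symmetric and uniformly sub-gaussian. Replacing $k$ by $-k$ conjugates them, and they are otherwise independent. For a pair $(f_0,f_1)$, one may use either the same coefficients or two independent families.

We study (1.1) with the data
$$(u,\partial_tu)|_{t=0}=(u_0+f_0^\omega,\ u_1+f_1^\omega), \tag{1.2}$$
where $(u_0,u_1)\in\dot H^1\times L^2$ and $(f_0,f_1)\in H^s\times H^{s-1}$. We write $F^\omega$ for the free wave with data $(f_0^\omega,f_1^\omega)$, and call $u-F^\omega$ the nonlinear component.

Pocovnicu [Po] proved that $u$ is almost surely global for every $s>0$, using an energy estimate of Burq and Tzvetkov [BT14]. For the Wiener randomization of radial functions, Dodson, Lührmann and Mendelson proved that the nonlinear component scatters in the energy space, first for $s>1/2$ [DLM20] and then for every $s>0$ [DLM19]. Bringmann [Br21] removed the symmetry assumption for the microlocal randomization and $s>11/12$. Spitz [Sp] reached $s>5/6$ by also randomizing in the angular variable. These works leave open whether non-radial data scatter in the whole range $s>0$ of global existence.

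### 1.2 Main results and ideas

Let $H^{s,\sigma}$ be the space of pairs with $\langle x\rangle^\sigma(f_0,f_1)\in H^s\times H^{s-1}$. For $0<\tau\le1$, we set
$$\|u(t)\|_{\mathcal H^\tau}:=\|\nabla_{t,x}u(t)\|_{H^{\tau-1}}.$$
The free flow preserves this norm, and $\mathcal H^1$ is the energy space. A function *scatters in $\mathcal H^\tau$* if, in each time direction, it approaches a free wave in this norm.

**Theorem 1.3** (Almost sure scattering). *Let*
$$s>\tfrac14,\qquad\sigma\ge0,\qquad\sigma>1-2s.$$
*Let $(u_0,u_1)\in\dot H^1\times L^2$ satisfy $\langle x\rangle^\sigma(\nabla u_0,u_1)\in L^2$. For the microlocal randomization, let $(f_0,f_1)\in H^{s,\sigma}$. For the Wiener randomization, let $(f_0,f_1)\in H^{s,\sigma'}$ with $\sigma'>\sigma+2$. Then the global solution of (1.1)–(1.2) almost surely has the following properties.*

1. *The nonlinear component $u-F^\omega$ scatters in $\mathcal H^{1/2}$.*
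2. *If $s>1/3$, then $u\in L^3_tL^6_x(\mathbb R\times\mathbb R^4)$ and $u-F^\omega$ scatters in the energy space.*

No smallness or symmetry is assumed. The case $\sigma=0$ contains the theorem of [Br21], but our main interest is the range $s\le1/2$. The next theorem shows that no polynomial weight can lower the exponent $1/3$.

**Theorem 1.4** (Almost sure failure of scattering). *Consider either randomization, and assume that the variances of the coefficients are bounded below by a positive constant. Let $(u_0,u_1)=0$, and let $\sigma\ge0$ be arbitrary.*

1. *If $0<s<1/3$, there is a pair $(f_0,f_1)\in H^{s,\sigma}$ such that, almost surely, $\sup_{t\ge0}\|(u-F^\omega)(t)\|_{\mathcal H^1}=\infty$.*
2. *If $0<s<1/12$, there is a pair $(f_0,f_1)\in H^{s,\sigma}$ such that, almost surely, $\sup_{t\ge0}\|(u-F^\omega)(t)\|_{\mathcal H^\tau}=\infty$ for every $\tau\in(0,1]$. In particular, $u$ is unbounded in $H^s\times H^{s-1}$ and does not scatter in any $\mathcal H^\tau$.*

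Three questions are not settled here. We do not treat the endpoint $s=1/3$. We do not know whether decay is necessary when $s\le1/2$. For scattering in $\mathcal H^s$, we only locate the threshold between $1/12$ and $1/4$.

We now describe the ideas. As observed in [Br21], the basic example is a wave packet $F$ of frequency $N$ and amplitude $a=N^{-s}$. It occupies a light-like tube of unit width and length $T=N$. It changes the energy $E$ of the nonlinear component $v$ by roughly
$$\iint Fv^2\partial_tv\lesssim aT^{1/2}\Big(\iint_{\rm tube}v^4\Big)^{1/2}E^{1/2}.$$
The energy flux bounds the integral over the tube by $E$, which only suffices for $s>1/2$.

For decaying data, we expect $v$ to be outgoing, so that its derivatives tangent to the light cone carry only the energy $ET^{-2\sigma}$. We use a Morawetz estimate in the three directions orthogonal to the tube. Its boundary term is the transverse momentum, which is bounded by the geometric mean of $E$ and $ET^{-2\sigma}$. This gives $\iint_{\rm tube}v^4\lesssim ET^{-\sigma}$, and hence the condition $\sigma>1-2s$.

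The rough forcing could destroy the outgoing property. We propagate it by a family of conformal energies, one for each time scale, and this step needs $s>1/4$. For tubes far from the light cone of the origin, a pointwise inequality (Lemma 4.1) lets us use the conformal flux without any loss in the angle.

The counterexamples come from the term $F^3$. The self-interaction of one packet is resonant, and produces a wave of energy norm $a^3N=N^{1-3s}$. Two parallel packets of frequencies $N$ and $2N$ also create a source at unit frequency, which radiates a wave of size $a^3N^{1/4}=N^{1/4-3s}$. This is a form of the rectification known in nonlinear optics [JMR]. In both cases the $L^3_tL^6_x$-norm of $F$ is large, so the standard perturbation theory does not apply. We control the true solution by its energy minus its momentum along the tube.

The conformal and Morawetz multipliers go back to [Mo62, Mo68, St]. For random data, conformal methods were used in [dS], Morawetz estimates in [DLM20], flux estimates along wave packets in [Br20, Br21], and higher Picard iterates in [BOP19]. Counterexamples assembled by finite speed of propagation appear in [BT08].

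## 2. Notation and preliminaries

We only consider $t\ge0$. We write $r=|x|$ and $\partial=\nabla_{t,x}$, and $\Box^{-1}$ denotes the Duhamel operator with zero data at $t=0$.

In Sections 2–5, the numbers $N,T\ge1$ are dyadic and $I_T=[T-1,2T-1]$. After decreasing $\sigma$ and then $s$, we may assume in these sections that
$$0\le\sigma\le\tfrac12-8\delta,\qquad s=s_0+5\delta,\qquad s_0:=\tfrac{1-\sigma}2, \tag{2.1}$$
where $0<\delta<1/100$. The original value of $s$ is needed again only at the end of Section 5. Implicit constants may depend on these parameters and on $(f_0,f_1)$.

### 2.1 Probability theory

Let a countable set $\mathcal A$ be partitioned into classes $\mathfrak g$. Suppose that $X_\alpha$ equals $X_{\mathfrak g}$ or $\overline{X_{\mathfrak g}}$ for $\alpha\in\mathfrak g$, where the $X_{\mathfrak g}$ are independent, symmetric and uniformly sub-gaussian. Let $a_\alpha\ge0$ satisfy
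$$\sum_{\mathfrak g}b_{\mathfrak g}^2\lesssim1,\qquad b_{\mathfrak g}:=\sum_{\alpha\in\mathfrak g}a_\alpha. \tag{2.2}$$

**Lemma 2.1.** *Let $n\in\{1,3\}$. There are weights $c_{\vec\alpha}\ge0$, $\vec\alpha\in\mathcal A^n$, with $\sum c_{\vec\alpha}\lesssim1$, such that for all bounded $m_{\vec\alpha}\in\mathbb C$ and all $2\le q<\infty$,*
$$\Big\|\sum_{\vec\alpha}m_{\vec\alpha}\prod_{i=1}^na_{\alpha_i}X_{\alpha_i}\Big\|_{L^q_\omega}^2\lesssim_q\sum_{\vec\alpha}c_{\vec\alpha}|m_{\vec\alpha}|^2.$$

*Proof.* We treat $n=3$, since $n=1$ is simpler. By symmetry, we may multiply the $X_{\mathfrak g}$ by independent signs. The sum becomes a cubic polynomial in these signs, whose coefficients satisfy
$$|C_{\mathfrak{ghi}}|\le|X_{\mathfrak g}X_{\mathfrak h}X_{\mathfrak i}|\,b_{\mathfrak g}b_{\mathfrak h}b_{\mathfrak i}\,\overline m_{\mathfrak{ghi}}.$$
Here $\overline m_{\mathfrak{ghi}}$ is the average of $|m_{\vec\alpha}|$ over $\mathfrak g\times\mathfrak h\times\mathfrak i$, with weights proportional to $a_{\alpha_1}a_{\alpha_2}a_{\alpha_3}$.

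By Bonami's inequality [Bo], the $L^q$-norm in the signs is comparable to the $L^2$-norm. Its square is therefore at most a constant times
$$\sum_{\mathfrak{g,h,i}}|C_{\mathfrak{ghi}}|^2+\sum_{\mathfrak h}\Big(\sum_{\mathfrak g}|C_{\mathfrak{ggh}}|+|C_{\mathfrak{ghg}}|+|C_{\mathfrak{hgg}}|\Big)^2.$$
Minkowski's inequality removes the factors $|X_{\mathfrak g}|$. By (2.2), we have $(\sum_{\mathfrak g}b_{\mathfrak g}^2\overline m)^2\lesssim\sum_{\mathfrak g}b_{\mathfrak g}^2\overline m^2$. Applying Jensen's inequality to $\overline m^2$ finishes the proof. ∎

We call a function $S\ge0$ *slowly varying* if its values at points of distance at most one are comparable.

**Lemma 2.2.** *Let $\Phi$ be a random $C^1$-function on $I_T\times\mathbb R^4$, and let $S$ be deterministic and slowly varying. Assume that $\|\Phi\|_{L^q_\omega}+N^{-1}\|\partial\Phi\|_{L^q_\omega}\lesssim_qS$ pointwise, for all $q<\infty$. Then $|\Phi|\le(NT)^{\delta/2}S+\mathfrak e$, where*
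$$\mathbb E\Big[\|\mathfrak e\|_{L^\infty_{t,x}}^6+\|\langle x/T\rangle^\sigma\mathfrak e\|_{L^6_{t,x}}^6\Big]\lesssim(NT)^{-100}\|\langle x/T\rangle^\sigma S\|_{L^6_{t,x}}^6.$$

*Proof.* Let $\mathfrak e=|\Phi|$ where $|\Phi|>(NT)^{\delta/2}S$, and $\mathfrak e=0$ elsewhere. Let $Q$ be a unit space-time cube and let $q>6$. Sobolev embedding on subcubes of side $N^{-1}$ gives $\mathbb E\sup_Q|\Phi|^q\lesssim N^5\inf_QS^q$. Hence
$$\mathbb E\sup_Q\mathfrak e^6\lesssim N^5(NT)^{-(q-6)\delta/2}\inf_QS^6.$$
We take $q$ large, multiply by the weight, and sum over $Q$. ∎

### 2.2 Harmonic analysis

The next lemma is a pointwise form of the refined dispersive estimate of [KT].

**Lemma 2.3.** *Fix $\chi\in C_c^\infty(\mathbb R^4)$. Write $k\in\mathbb Z^4$ as $|k|\theta$ with $|\theta|=1$, and let $\rho=1+|t|/\langle k\rangle$.*

1. *Let $|k|$ be large, and let $m$ be smooth and homogeneous of degree $j$. The kernel of the multiplier $e^{\mp it|\xi|}m(\xi)\chi(\xi-k)$ is $O\big(|k|^j\rho^{-3/2}\langle(x\mp t\theta)/\rho\rangle^{-20}\big)$.*
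2. *For every $k$, the kernel $\mathcal K$ of $|\xi|^{-1}\sin(t|\xi|)\chi(\xi-k)$ satisfies*
$$|\mathcal K|+\langle k\rangle^{-1}|\partial\mathcal K|\lesssim\kappa_k(t,x):=\langle k\rangle^{-1}\rho^{-3/2}\sum_\pm\langle(x\mp t\theta)/\rho\rangle^{-20}.$$

*Proof.* On the support of $\chi(\cdot-k)$, all derivatives of $|k|(|\xi|-\theta\cdot\xi)$ are bounded, and its Hessian on $\theta^\perp$ is uniformly non-degenerate. Stationary phase gives the factor $\rho^{-3/2}$. If $|x\mp t\theta|\gg\rho$, integration by parts gives any negative power of $|x\mp t\theta|$. This proves (1), and also (2) for large $k$. For bounded $k$, the kernel is a free wave with Schwartz data. It is therefore $O(\langle t\rangle^{-3/2})$, and it decays rapidly in the region $|x|\ge2|t|$. ∎

### 2.3 Strichartz estimates and the forced equation

Let $F_N$ be the part of $F^\omega$ with $N\le|k|<2N$. Suppose that $2\le p,q\le\infty$ and $\frac1q+\frac3{2p}\le\frac34$. The probabilistic Strichartz estimates of [DLM20] and [Br21, Section 3] give, almost surely,
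$$\|F_N\|_{L^q_tL^p_x(\mathbb R\times\mathbb R^4)}\lesssim_{\omega,\varepsilon}N^{\frac1q-s+\varepsilon}\qquad\text{for all }\varepsilon>0. \tag{2.3}$$

**Proposition 2.4** ([DLM20, Theorem 1.3 and Remark 1.5]). *Consider $\Box v=(v+F)^3$ with data in $\dot H^1\times L^2$.*

1. *If $F\in L^3_{t,\rm loc}L^6_x\cap L^1_{t,\rm loc}L^\infty_x$, there is a unique global solution in $C_t\mathcal H^1\cap L^3_{t,\rm loc}L^6_x$.*
2. *If $F\in L^3_tL^6_x$ and $E[v]$ is bounded on the maximal interval of existence, then $v$ is global, lies in $L^3_tL^6_x$, and scatters in $\mathcal H^1$.*

By (2.3) and part (1), the solution $u$ is almost surely global for both randomizations and every $s>0$. We also record the basic energy inequality
$$\tfrac d{dt}E[v]^{1/2}\lesssim\|F\|_{L^\infty_x}E[v]^{1/2}+\|F\|_{L^6_x}^3. \tag{2.4}$$

## 3. Wave packet estimates

A *tube function* with direction $\theta\in S^3$ is a function of the form
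$$w(t,x)=\rho^{-3/2}\langle(x-x_0-t\theta)/\rho\rangle^{-10},\qquad\rho\ge1,\quad x_0\in\mathbb R^4.$$
It satisfies
$$\|w(t)\|_{L^3_x}\lesssim1,\qquad w\le h(t-\theta\cdot x)\ \text{ for some $h$ with }\|h\|_{L^1(\mathbb R)}\lesssim1. \tag{3.1}$$
The following definition collects everything that the nonlinear argument needs from the random data.

**Definition 3.1.** A pair of functions $(F,z)$ is *$\eta$-admissible* if the following holds on each slab $I_T\times\mathbb R^4$. There are tube functions $w_j$ with directions $\theta_j$, weights $c_j\ge0$ with $\sum c_j\le1$, and a splitting $F=F^{\rm near}+F^{\rm far}$. With
$$A^2:=\sum_jc_jw_j1_{\{|x-t\theta_j|\le T^{1/2}\}},\qquad Z:=|F^{\rm far}|+|z|,$$
they satisfy
$$|F^{\rm near}|\le\eta T^{-s_0-\delta}\langle t-r\rangle^{-\sigma}A, \tag{3.2}$$
$$Z^2\le\eta^2T^{-1-2\delta}\Big(\sum_jc_jw_j+\frac1{\min(T,\langle t-r\rangle)}\Big), \tag{3.3}$$
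$$\|\langle x/T\rangle^\sigma Z\|_{L^6(I_T\times\mathbb R^4)}\le\eta T^{-\frac13-\delta}. \tag{3.4}$$

**Proposition 3.2** (Truncation to high frequencies). *Let $\eta>0$. Almost surely, there is an $N_0$ such that $F=\sum_{N\ge N_0}F_N$ and $z=\Box^{-1}F^3$ form an $\eta$-admissible pair.*

We first split the linear evolution into packets. For $\alpha=(k,l,j,\pm)$ with $|k|$ large and $j\in\{0,1\}$, we set $\theta_\alpha=\pm k/|k|$ and
$$a_\alpha=|k|^{s-j}\langle l\rangle^\sigma\|\langle x-l\rangle^{30}P_k(\varphi_lf_j)\|_{L^2},\qquad a_\alpha F_\alpha=\tfrac12e^{\mp it|\nabla|}\big(\pm i|\nabla|^{-1}\big)^jP_k(\varphi_lf_j).$$
Indices with $a_\alpha=0$ are omitted. Then $F_N=\sum X_\alpha a_\alpha F_\alpha$, where the sum runs over $N\le|k|<2N$.

Plancherel's theorem gives
$$\sum_\alpha a_\alpha^2\lesssim\sum_{l,j}\langle l\rangle^{2\sigma}\|\varphi_lf_j\|^2_{H^{s-j}}\lesssim\|(f_0,f_1)\|^2_{H^{s,\sigma}}.$$
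This proves (2.2) for the microlocal randomization, whose classes have bounded size. For the Wiener randomization, each class contains all values of $l$. In that case (2.2) follows from Cauchy–Schwarz in $l$, since $\sigma'-\sigma>2$. This is the only point where the two randomizations are treated differently.

Let $\rho_\alpha=1+t/|k|$ and $y=x-l-t\theta_\alpha$. Lemma 2.3 and Plancherel's theorem yield
$$|F_\alpha|+|k|^{-1}|\partial F_\alpha|\lesssim|k|^{-s}\langle l\rangle^{-\sigma}\rho_\alpha^{-3/2}\langle y/\rho_\alpha\rangle^{-20},\qquad\|\langle y/\rho_\alpha\rangle F_\alpha\|_{L^2_x}\lesssim|k|^{-s}\langle l\rangle^{-\sigma}. \tag{3.5}$$
We have $\langle x-t\theta_\alpha\rangle\lesssim\langle l\rangle\rho_\alpha\langle y/\rho_\alpha\rangle$, and therefore
$$\|\langle x-t\theta_\alpha\rangle^\sigma F_\alpha\|_{L^2_x}\lesssim|k|^{-s}\rho_\alpha^\sigma. \tag{3.6}$$
Moreover, $|k|\rho_\alpha\gtrsim T$ on $I_T$, and $s_0+3\delta+\sigma\le3/4$ by (2.1). Thus, on $I_T\times\mathbb R^4$,
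$$|F_\alpha|+|k|^{-1}|\partial F_\alpha|\lesssim|k|^{-2\delta}T^{-s_0-3\delta}\langle x-t\theta_\alpha\rangle^{-\sigma}w_\alpha^{1/2}, \tag{3.7}$$
where $w_\alpha$ is the tube function with $x_0=l$, $\theta=\theta_\alpha$ and $\rho=1+T/|k|$.

**Lemma 3.3** (Interaction of three packets). *Let $z_{\vec\alpha}=\Box^{-1}(F_{\alpha_1}F_{\alpha_2}F_{\alpha_3})$, where $\max|k_i|\sim N$. On $I_T\times\mathbb R^4$, there is a slowly varying function $m_{\vec\alpha}\gtrsim|z_{\vec\alpha}|+N^{-1}|\partial z_{\vec\alpha}|$ such that*
$$m_{\vec\alpha}\lesssim N^{-\delta}T^{-\frac12-3\delta}\min(T,\langle t-r\rangle)^{-\frac12},\qquad\|\langle x/T\rangle^\sigma m_{\vec\alpha}(t)\|_{L^6_x}\lesssim N^{-\delta}T^{-\frac7{12}}.$$

*Proof.* We order the frequencies so that $|k_1|\ge|k_2|\ge|k_3|$, and write $\Pi=F_{\alpha_1}F_{\alpha_2}F_{\alpha_3}$ and $\theta_1=\theta_{\alpha_1}$. We estimate the first factor by (3.6), the second in $L^2$, and the third in $L^\infty$. Since $\rho_{\alpha_1}\le\rho_{\alpha_3}$ and $\frac32-\sigma\ge3s_0$, we obtain
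$$\int\langle y-t'\theta_1\rangle^\sigma|\Pi(t',y)|\,dy\lesssim N^{-5\delta}|k_3|^{-3s_0}\rho_{\alpha_3}^{\sigma-3/2}\lesssim N^{-5\delta}\langle t'\rangle^{-3s_0}. \tag{3.8}$$

The Fourier support of $\Pi$ lies within distance $O(1)$ of $k=k_1+k_2+k_3$. By Lemma 2.3, we may take
$$m_{\vec\alpha}(t,x)=\int_0^{2T}\!\!\int\kappa_k(t-t',x-y)|\Pi(t',y)|\,dy\,dt'.$$
This function is slowly varying because $\kappa_k$ is. Write $k=|k|\theta$, $\tau=t-t'$ and $\rho=1+|\tau|/\langle k\rangle$.

We have $\|\langle x/T\rangle^\sigma\kappa_k(\tau)\|_{L^6_x}\lesssim\langle\tau\rangle^{-5/6}$, $\langle y/T\rangle\lesssim\langle y-t'\theta_1\rangle$ and $3s_0\ge3/4$. The $L^6$-bound thus follows from (3.8) and
$$\int_0^{2T}\langle t'\rangle^{-3/4}\langle t-t'\rangle^{-5/6}dt'\lesssim T^{-7/12}.$$

For the pointwise bound, fix a sign in $\kappa_k$ and let $b=x-t'\theta_1\mp\tau\theta$. By (3.8), the set where $\langle y-t'\theta_1\rangle\ge\langle t'\rangle$ contributes at most
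$$N^{-5\delta}\langle t'\rangle^{-5/4}\langle k\rangle^{-1}\rho^{-3/2}$$
to the $y$-integral. On the complement of this set,
$$\langle b/\rho\rangle^{1/2}\lesssim\langle t'\rangle^{\frac12-\sigma}\langle y-t'\theta_1\rangle^\sigma\langle(x-y\mp\tau\theta)/\rho\rangle^{1/2}.$$
Since $3s_0-\frac12+\sigma\ge\frac34+4\delta$, the complement contributes at most
$$N^{-5\delta}\langle t'\rangle^{-\frac34-4\delta}\langle k\rangle^{-1}\rho^{-3/2}\langle b/\rho\rangle^{-1/2}.$$
Next, we use $\langle b/\rho\rangle^{-1/2}\le\rho^{1/4}\langle b\rangle^{-1/4+\delta}$ and $N^{-4\delta}\langle k\rangle^{-1}\rho^{-5/4}\lesssim\langle\tau\rangle^{-1-4\delta}$. This leads to
$$m_{\vec\alpha}\lesssim N^{-\delta}\sum_\pm\int_0^{2T}\langle\tau\rangle^{-1-4\delta}\Big(\langle t'\rangle^{-\frac54}+\langle t'\rangle^{-\frac34-4\delta}\langle b\rangle^{-\frac14+\delta}\Big)dt'.$$

The first summand integrates to $O(T^{-1-4\delta})$. For the second, note that $b$ is affine in $\tau$, and that $|b|\ge|t-r|$ at $\tau=0$. Projecting $b$ onto its direction at $\tau=0$, we find that
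$$\frac1R\int_{-R}^R\langle b\rangle^{-\beta}d\tau\lesssim_\beta\langle t-r\rangle^{-\beta}\qquad\text{for }0<\beta<1,\ R>0.$$
If $|\tau|\le T/10$, then $\langle t'\rangle\sim T$, and we apply this bound on dyadic intervals in $\tau$. If $|\tau|\ge T/10$, we discard the factor $\langle t'\rangle^{-4\delta}$ and use Hölder's inequality, which is possible because $\frac34+(\frac14-\delta)<1$. Both regions contribute $O(T^{-3/4-4\delta}\langle t-r\rangle^{-1/4+\delta})$, which is acceptable. ∎

*Proof of Proposition 3.2.* Fix a large deterministic $N_0$. Let $z_N$ be the part of $z$ with $N\le\max|k_i|<2N$. We apply Lemmas 2.1 and 2.2 to $F_N$, using (3.7), and to $z_N$, using Lemma 3.3. By Markov's inequality, outside an event of probability $O(N_0^{-1})$, all the errors $\mathfrak e$ are at most $(NT)^{-10}$ in both norms of Lemma 2.2.

Summing over $N\ge N_0$ shows that $|z|$ obeys (3.3) and (3.4) with $\eta=CN_0^{-\delta/2}$. It also gives
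$$|F|\lesssim N_0^{-\delta}T^{-s_0-2\delta}\Big(\sum_\alpha c_\alpha\langle x-t\theta_\alpha\rangle^{-2\sigma}w_\alpha\Big)^{1/2}+\mathfrak e,$$
where $\mathfrak e=O((N_0T)^{-10})$ in both norms.

We split this sum according to whether $|x-t\theta_\alpha|\le T^{1/2}$. In the near part, we use $|x-t\theta_\alpha|\ge|t-r|$. In the far part, we use
$$\langle x/T\rangle^\sigma\langle x-t\theta_\alpha\rangle^{-\sigma}\lesssim T^{-\sigma/2},\qquad s_0+\tfrac\sigma2=\tfrac12,$$
together with (3.1). Let $F^{\rm near}=F$ at the points where the near part dominates both the far part and $\mathfrak e$, and let $F^{\rm near}=0$ elsewhere. After normalizing the weights, (3.2)–(3.4) hold with $\eta=CN_0^{-\delta/2}$. Letting $N_0\to\infty$ completes the proof. ∎

## 4. Nonlinear evolution: Flux and Morawetz estimates

In this section, $v\in C_t\mathcal H^1\cap L^3_tL^6_x$ solves
$$\Box v=v^3+\mathcal N,\qquad\mathcal N\in L^1_tL^2_x,$$
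on a finite interval $[0,T_*]$. All time integrals are restricted to this interval. The multiplier identities below are justified by mollification.

We assume that $\langle x\rangle^\sigma\partial v(0)\in L^2$. By the Hardy and Sobolev inequalities,
$$E_\sigma:=\int\langle x\rangle^{2\sigma}\big(|\partial v|^2+v^4+\langle x\rangle^{-2}v^2\big)(0,x)\,dx<\infty.$$

### 4.1 Conformal flux estimates

For a dyadic time scale $\Theta\ge1$, let $\lambda=\Theta^{2-2\sigma}$ and
$$K=K_\Theta:=\partial_t+\lambda^{-1}\big((t^2+r^2)\partial_t+2tx\cdot\nabla\big),\qquad\Lambda:=\big(\lambda+(t+r)^2\big)\big(\lambda+(t-r)^2\big).$$
Let $g$ be the Minkowski metric of signature $(-,+,+,+,+)$. Then $g(K,K)=-\Lambda/\lambda^2$, so $K$ is future timelike. We define
$$\psi=\Lambda^{-3/4},\qquad Dv=\psi\,\partial(v/\psi),\qquad V=\frac{9\lambda}{2\Lambda}v^2+\frac14v^4,$$
and, for vectors $U$ and $U'$,
$$\mathcal T(U,U')=(D_Uv)(D_{U'}v)-g(U,U')\big(\tfrac12D^\mu vD_\mu v+V\big).$$
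Up to a conformal factor, this is the energy-momentum tensor on the Einstein cylinder. We also allow $\Theta=\infty$, in which case $K=\partial_t$, $D=\partial$ and $V=v^4/4$.

Direct differentiation gives
$$\partial_\mu K_\nu+\partial_\nu K_\mu=\frac{4t}\lambda g_{\mu\nu},\qquad K\Lambda=\frac{4t}\lambda\Lambda,\qquad\Box\psi=-\frac{9\lambda}\Lambda\psi.$$
It follows that $D_Kv=Kv+3tv/\lambda$ and $\psi^{-1}\partial^\mu(\psi D_\mu v)=\partial_vV+\mathcal N$. When we take the divergence of $\mathcal T(K,\cdot)$, the quadratic terms cancel, and we obtain
$$\partial_t\mathcal T(K,\partial_t)-\sum_{i=1}^4\partial_i\mathcal T(K,\partial_i)=-\frac t{2\lambda}v^4-\mathcal ND_Kv. \tag{4.1}$$
For future causal vectors $U$ and $U'$, we have the dominant energy condition
$$\mathcal T(U,U')\ge-g(U,U')V\ge0. \tag{4.2}$$

**Lemma 4.1.** *Let $L=\partial_t+\theta\cdot\nabla$ with $|\theta|=1$. Let $K^0$ be the time component of $K$, and let $d=-g(K,L)$. Then*
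$$(D_Kv)^2\lesssim K^0\,\mathcal T(K,L)+d\,\mathcal T(K,\partial_t)\lesssim K^0\,\mathcal T(K,\partial_t), \tag{4.3}$$
$$(D_Kv)^2v^4\lesssim\mathcal T(K,L)\,\mathcal T(K,\partial_t). \tag{4.4}$$

*Proof.* In the rest frame of $K$, one sees that $(D_Kv)^2\le2\mathcal T(K,K)$. The vector $2K^0L+2d\,\partial_t-K$ has time component $K^0+2d$. The squared length of its spatial part is at most $4K^0d+(K^0)^2$. It is therefore future causal, and (4.2) gives the first inequality in (4.3). The second follows from $d\le2K^0$ and $\mathcal T(K,L)\le2\mathcal T(K,\partial_t)$.

By (4.2), we also have $K^0v^4\le4\mathcal T(K,\partial_t)$ and $d\,v^4\le4\mathcal T(K,L)$. Multiplying the first inequality in (4.3) by $v^4$ thus proves (4.4). ∎

Let $\Gamma_\Theta=\{0\le t\le T_*,\ t+r\le20\Theta\}$. All our estimates are expressed through the finite quantity
$$B:=1+E_\sigma+\|\mathcal N\|^2_{L^1_tL^2_x}+\max_{\Theta\le T_*+1}\iint_{\Gamma_\Theta}|\mathcal ND_{K_\Theta}v|\,dx\,dt.$$

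**Lemma 4.2** (Flux estimate). *Let $\Theta\le T_*+1$ or $\Theta=\infty$. Let $p(x)=\theta\cdot x$ with $|\theta|=1$, or $p(x)=|x|$, and set $L=\partial_t+\nabla p\cdot\nabla$. Then, for all $h\ge0$,*
$$\sup_t\int1_{\Gamma_\Theta}\mathcal T(K,\partial_t)\,dx\lesssim B,\qquad\iint_{\Gamma_\Theta}h(t-p(x))\,\mathcal T(K,L)\,dx\,dt\lesssim\|h\|_{L^1}B.$$

*Proof.* The energy inequality gives $E[v]\lesssim B$, and hence $\iint|\mathcal N\partial_tv|\lesssim B$. At time zero,
$$\mathcal T(K,\partial_t)\lesssim(1+r^2/\lambda)(|\partial v|^2+v^4)+v^2/\lambda.$$
For $r\le20\Theta$, our choice of $\lambda$ ensures that $r^2/\lambda\lesssim\langle r\rangle^{2\sigma}$ and $1/\lambda\lesssim\langle r\rangle^{2\sigma-2}$. The initial integral is therefore $O(E_\sigma)$.

We now integrate (4.1) over $\Gamma_\Theta$ up to time $t$. By (4.2), the flux through the lateral boundary has a favourable sign, which proves the first bound. For the second, we first multiply (4.1) by $\int_{t-p(x)}^\infty h$. The derivatives of this factor produce the term $h\,\mathcal T(K,L)$. ∎

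### 4.2 A Morawetz estimate transverse to a light ray

**Proposition 4.3.** *Let $T\le T_*+1$, and let $w$ be a tube function with direction $\theta$. Then*
$$\int_{I_T}\int_{|x-t\theta|\le T^{1/2}}\big(wv^4+w^2v^2\big)\,dx\,dt\lesssim BT^{-\sigma}.$$

*Proof.* We may assume that $\theta=e_1$. We write $x=(x_1,x')$, $\nabla'=\nabla_{x'}$, $L=\partial_t+\partial_1$, and $\ell=T^{1-\sigma}\in[T^{1/2},T]$.

*Step 1: Tangential derivatives.* We claim that, for $t\in I_T$,
$$\int_{|x-te_1|\le8\ell}\big(|Lv|^2+|\nabla'v|^2+v^4+\ell^{-2}v^2\big)dx\lesssim BT^{-2\sigma}. \tag{4.5}$$
If $T^\sigma\lesssim1$, this follows from $E[v]\lesssim B$ and Sobolev embedding. Otherwise, $r\sim T$ on the shell $|r-t|\le8\ell$. We take $\Theta=T$, so that $\lambda=\ell^2$, and write
$$K=\frac{\lambda+(t+r)^2}{2\lambda}(\partial_t+\partial_r)+\frac{\lambda+(t-r)^2}{2\lambda}(\partial_t-\partial_r).$$
On the shell, we have $\Lambda\sim T^2\lambda$ and $|(\partial_t+\partial_r)\psi|\lesssim\psi/T$. Hence
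$$\mathcal T(K,\partial_t)\gtrsim T^{2\sigma}\big(|(\partial_t+\partial_r)v|^2+|\nabla_{\rm ang}v|^2+v^4+T^{-2}v^2\big),$$
where $\nabla_{\rm ang}$ is the part of the gradient tangent to spheres. By Lemma 4.2, the integral of this expression over the shell is $O(B)$.

On the ball in (4.5), we have $|x/r-e_1|\lesssim T^{-\sigma}$. Changing from the radial frame to $L$ and $\nabla'$ therefore costs $O(T^{-\sigma}|\nabla v|)$. This controls the first three terms in (4.5). The ball meets each sphere $S_r$ in a set of measure $O(\ell^3)$. On this set, the integral of $\ell^{-2}v^2$ is bounded by a constant times
$$\|v\|^2_{L^6(S_r)}\lesssim\int_{S_r}|\nabla_{\rm ang}v|^2+r^{-2}v^2.$$
Integrating in $r$ proves (4.5).

*Step 2: The multiplier.* Let $x_0$ and $\rho$ be the parameters of $w$. We set $y=x'-x_0'$ and $\phi=(\rho^2+|y|^2)^{1/2}$. On the region of integration,
$$w\lesssim\phi^{-1},\qquad w^2\lesssim\rho^4\phi^{-7}. \tag{4.6}$$
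If $\rho>\ell$ or $|x_0'|>2\ell$, then $w\le\ell^{-3/2}$ on this region, so (4.6) also holds with $(\rho,x_0')$ replaced by $(\ell,0)$. We may thus assume that $\rho\le\ell$ and $|x_0'|\le2\ell$.

The function $\phi$ is convex. Since $y\in\mathbb R^3$, it satisfies
$$\Delta'\phi\ge2\phi^{-1},\qquad-\Delta'\Delta'\phi=15\rho^4\phi^{-7}.$$
Let $0\le\chi_0\in C_c^\infty([-4,4])$ equal one on $[-3,3]$, and set
$$\chi=\chi_0\Big(\frac{x_1-t}\ell\Big)\chi_0\Big(\frac{|y|}\ell\Big),\qquad b=\chi\nabla'\phi,\qquad q=\nabla'\cdot b,\qquad\mathsf M=b\cdot\nabla'+\tfrac12q.$$
The cutoff $\chi$ equals one on the region of integration, and it is supported in the ball from (4.5). Let $\mathsf M_1=[\partial_1,\mathsf M]=-[\partial_t,\mathsf M]$. Since $\mathsf M$ is antisymmetric, integration by parts gives
$$-\frac d{dt}\int\partial_tv\,\mathsf Mv=\int\Big(\sum_{i,j\ge2}\partial_ib_j\,\partial_iv\,\partial_jv-\tfrac14(\Delta'q)v^2+\tfrac14qv^4+Lv\,\mathsf M_1v+\mathcal N\,\mathsf Mv\Big). \tag{4.7}$$
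The point of this choice is that $(\partial_t-\partial_1)v$ does not appear on the right-hand side.

*Step 3: The error terms.* By (4.5) and Hardy's inequality on the three-dimensional ball $|y|\le4\ell$,
$$\|\mathsf Mv\|_{L^2_x}+\ell\|\mathsf M_1v\|_{L^2_x}\lesssim B^{1/2}T^{-\sigma}.$$
We integrate (4.7) over $I_T$. The boundary terms and the term containing $\mathcal N$ are $O(BT^{-\sigma})$. The term $Lv\,\mathsf M_1v$ contributes $O(T\ell^{-1}BT^{-2\sigma})=O(BT^{-\sigma})$.

Wherever an $x'$-derivative falls on $\chi$, we have $\phi\sim\ell$. These terms are bounded by $\ell^{-1}(|\nabla'v|^2+v^4+\ell^{-2}v^2)$, so they also contribute $O(BT^{-\sigma})$. The remaining terms dominate $\chi(\phi^{-1}v^4+\rho^4\phi^{-7}v^2)$, and (4.6) finishes the proof. ∎

## 5. The energy increment

**Proposition 5.1.** *There is an $\eta=\eta(\sigma,\delta)>0$ with the following property. Let $F,z\in L^3_{t,\rm loc}L^6_x$ form an $\eta$-admissible pair, and let $v$ be as in Section 4, with*
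$$\mathcal N=(v+F+z)^3-v^3-F^3.$$
*Then $B\lesssim1+E_\sigma$, uniformly in $T_*$.*

*Proof.* On $I_T\times\mathbb R^4$, Young's inequality gives
$$|\mathcal N|\lesssim\mathcal N_1+Zv^2+Z^3,\qquad\mathcal N_1:=|F^{\rm near}|v^2+|F^{\rm near}|^2(|v|+Z).$$
We show that each $\mathcal N'\in\{\mathcal N_1,Zv^2,Z^3\}$ satisfies
$$B^{1/2}\|\mathcal N'\|_{L^1_tL^2_x(I_T\times\mathbb R^4)}+\int_{I_T}\!\int1_{\Gamma_\Theta}\,\mathcal N'|D_{K_\Theta}v|\lesssim\eta T^{-\delta/2}B \tag{5.1}$$
for all $T,\Theta\le T_*+1$. Summing over $T$ then gives $B\le1+E_\sigma+C\eta B$, which proves the proposition.

*Step 1: Near tubes.* By (3.2),
$$\langle t-r\rangle^\sigma\mathcal N_1\lesssim\eta T^{-s_0-\delta}\big(Av^2+A^2|v|+T^{-s_0}A^2Z\big).$$
Jensen's inequality gives $A^4\le\sum c_jw_j^21_{\{|x-t\theta_j|\le T^{1/2}\}}$. Proposition 4.3 therefore bounds the first two terms in $L^2_{t,x}$ by $B^{1/2}T^{-\sigma/2}$. The third term obeys the same bound, since $s_0\ge\sigma/2$, $\|A^2\|_{L^\infty_tL^3_x}\lesssim1$, and $\|Z\|_{L^2_tL^6_x}\lesssim1$ by (3.4). As $s_0+\sigma/2=1/2$, we conclude that
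$$\|\langle t-r\rangle^\sigma\mathcal N_1\|_{L^2(I_T\times\mathbb R^4)}\lesssim\eta T^{-\frac12-\delta}B^{1/2}. \tag{5.2}$$
This controls the first term in (5.1), and also $\iint\mathcal N_1|\partial_tv|$.

The second term in (5.1) vanishes unless $T\lesssim\Theta$. In that case, $D_{K_\Theta}v$ is a linear combination of $D_{K_T}v$ and $\partial_tv$ with bounded coefficients. We may thus take $\Theta=T$.

The function $\mathcal N_1$ is supported in $\{|t-r|\le T^{1/2}\}$, and hence in $\Gamma_T$. We apply (4.3) with $L=\partial_t+\partial_r$. On the support, $K^0\lesssim T^{2\sigma}$ and $d=1+(t-r)^2/\lambda\lesssim1$, so
$$|D_Kv|\lesssim T^\sigma\mathcal T(K,L)^{1/2}+\mathcal T(K,\partial_t)^{1/2}.$$
We use Lemma 4.2 with $h(y)=\langle y\rangle^{-2\sigma}1_{\{|y|\le T^{1/2}\}}$, whose integral is $O(T^{1/2-\sigma})$. By (5.2) and Cauchy–Schwarz,
$$\int_{I_T}\!\int\mathcal N_1|D_Kv|\lesssim\eta T^{-\frac12-\delta}\big(T^{\frac14+\frac\sigma2}+T^{\frac12}\big)B\lesssim\eta T^{-\delta}B.$$
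The last inequality uses $\sigma\le1/2$, which corresponds to our assumption $s>1/4$.

*Step 2: Far tubes and the cubic iterate.* By (3.1) and (3.3),
$$Z^2\lesssim\eta^2T^{-1-2\delta}\Big(\sum_jh_j(t-p_j(x))+T^{-1}\Big),\qquad\sum_j\|h_j\|_{L^1}\lesssim\log(2T).$$
Here each $p_j$ is either $\theta_j\cdot x$ or $|x|$. Let $L_j=\partial_t+\nabla p_j\cdot\nabla$.

For $\Theta=\infty$, we have $v^4\le4\mathcal T(\partial_t,L_j)$. Lemma 4.2 thus yields $\|Zv^2\|_{L^2_{t,x}}^2\lesssim\eta^2T^{-1-\delta}B$, which controls the first term in (5.1).

For finite $\Theta$, we apply (4.4) to each summand, and obtain
$$Z^2v^4(D_Kv)^2\lesssim\eta^2T^{-1-2\delta}\Big(\sum_jh_j(t-p_j)\mathcal T(K,L_j)+T^{-1}\mathcal T(K,\partial_t)\Big)\mathcal T(K,\partial_t).$$
Over $\Gamma_\Theta\cap\{t\in I_T\}$, the expression in brackets has integral $O(B\log(2T))$, and the last factor has integral $O(TB)$. Cauchy–Schwarz now gives the second bound in (5.1).

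*Step 3: The source term.* On $\Gamma_\Theta$, we have $K^0\lesssim\langle t+r\rangle^{2\sigma}$. By (4.3) and Lemma 4.2, both terms in (5.1) are bounded by
$$B^{1/2}\|\langle t+r\rangle^\sigma Z^3\|_{L^1_tL^2_x}\lesssim B^{1/2}T^{\sigma+\frac12}\|\langle x/T\rangle^\sigma Z\|^3_{L^6_{t,x}}\lesssim\eta^3T^{-3\delta}B.$$
This completes the proof. ∎

*Proof of Theorem 1.3.* Let $\eta$ be as in Proposition 5.1, and let $F$ and $z$ be as in Proposition 3.2. By (2.3) and Strichartz estimates, $F,z\in L^3_{t,\rm loc}L^6_x$ and $z\in C_t\mathcal H^1$.

We write $u=F+z+v$. The data of $v$ consist of $(u_0,u_1)$ and finitely many frequency blocks of $(f_0^\omega,f_1^\omega)$. Hence $E_\sigma<\infty$ almost surely. Letting $T_*\to\infty$ in Proposition 5.1, we obtain
$$\sup_{t\ge0}E[v](t)<\infty,\qquad\mathcal N\in L^1_tL^2_x([0,\infty)\times\mathbb R^4).$$
The function $G=\Box^{-1}(1_{t\ge0}\mathcal N)$ therefore lies in $L^3_tL^6_x$ and scatters in $\mathcal H^1$. The function $v-G$ has bounded energy and solves the forced equation with forcing $G$. By Proposition 2.4, $v$ lies in $L^3_tL^6_x$ and scatters in $\mathcal H^1$.

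The difference $F^\omega-F$ is a free wave of finite energy, so it only remains to consider $z$. Since $s>7/30$, the estimate (2.3) gives $F^3\in L^{10/7}_{t,x}$. By Strichartz's inequality, $z$ scatters in $\dot H^{1/2}\times\dot H^{-1/2}$, which embeds into $\mathcal H^{1/2}$. This proves (1).

If the original exponent satisfies $s>1/3$, then (2.3) gives $F\in L^3_tL^6_x$. In that case, $z$ lies in $L^3_tL^6_x$ and scatters in $\mathcal H^1$, which proves (2). ∎

## 6. Failure of scattering

In this section we prove Theorem 1.4, and we no longer impose (2.1). We keep the notation $x=(x_1,x')$ and $L=\partial_t+\partial_1$, and we set $\underline L=\partial_t-\partial_1$.

### 6.1 The initial data

Choose $\varepsilon>0$ so small that $s_1:=s+(\sigma+1)\varepsilon$ is less than $1/3$ in case (1), and less than $1/12$ in case (2). Choose large integers $N_j$ such that $R_j:=\lceil N_j^\varepsilon\rceil$ satisfies $R_{j+1}\ge N_j^2$. Let $0\le g\in C_c^\infty(\{|x|\le\frac1{100}\})$ be even and nonzero, so that $\widehat g>0$ on $\{|\xi|\le10\}$. We define $f_1=0$ and
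$$f_0=\sum_jN_j^{-s_1}g_j(x-R_je_1),\qquad g_j(x)=\big(\cos(N_jx_1)+\cos(2N_jx_1)\big)g(x).$$
The $j$-th summand has norm $O(N_j^{-\varepsilon})$ in $H^{s,\sigma}$.

Each summand meets the support of only one $\varphi_l$. For both randomizations, the $j$-th summand thus becomes, in coordinates centred at $R_je_1$,
$$N_j^{-s_1}\operatorname{Re}\sum_{n=1}^2e^{inN_jx_1}\sum_{m\in\mathbb Z^4}X_{nN_je_1+m}P_mg.$$
In the microlocal case, $X_k$ stands for $X_{k,R_je_1}$. Let $G_{n,j}$ be the part of the inner sum with $|m|\le N_j/10$. The pairs $(G_{1,j},G_{2,j})$ are independent for different $j$.

We write $\lessapprox$ for an inequality that holds up to a factor $C_\beta N_j^\beta$ for every $\beta>0$. The constant may depend on $\omega$, but not on $j$. Every Schwartz seminorm of $P_mg$ decays rapidly in $m$. By the Borel–Cantelli lemma, almost surely, all seminorms of $G_{n,j}$ are $\lessapprox1$, and those of the discarded sums decay faster than any power of $N_j$.

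**Lemma 6.1.** *There are a constant $c>0$ and a complex-valued $h\in C_c^\infty(\mathbb R)$ with $\int h=0$ such that*
$$Y_j:=\int\operatorname{Re}\big(G_{1,j}^2\overline{G_{2,j}}\big)h(x_1)\,dx$$
*almost surely satisfies $|Y_j|\ge c$ for infinitely many $j$.*

*Proof.* Let $p(x_1)=\int P_{2e_1}g\,P_{3e_1}g\,\overline{P_0g}\,dx'$. Its Fourier transform is supported in $(0,\infty)$ and is positive at $5$. Thus $p$, $\bar p$ and $1$ are linearly independent, and we can choose $h$ with $\int ph=1$ and $\int\bar ph=\int h=0$.

The part of $Y_j$ that is odd in each of the variables $X_{(N_j+2)e_1}$, $X_{(N_j+3)e_1}$ and $X_{2N_je_1}$ equals
$$X_{(N_j+2)e_1}X_{(N_j+3)e_1}\overline{X_{2N_je_1}}.$$
By symmetry, it is orthogonal to the rest of $Y_j$. Hence $\mathbb E|Y_j|^2\gtrsim1$, while $\mathbb E|Y_j|^4\lesssim1$. The Paley–Zygmund inequality and the second Borel–Cantelli lemma complete the proof. ∎

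From now on, $j$ is large and $|Y_j|\ge c$. We drop the index $j$ and move the origin to $R_je_1$. We set
$$a=N^{-s_1},\qquad R=N^\vartheta,\qquad T=N/R,$$
where $\vartheta\in(0,\varepsilon)$ is sufficiently small. The data do not depend on $\vartheta$.

The packets travelling to the right and to the left are
$$F^\pm=\frac a2\operatorname{Re}\,e^{\mp it|\nabla|}\sum_{n=1}^2e^{inNx_1}G_n.$$
We can write
$$F^+=\frac a2\operatorname{Re}\sum_{n=1}^2e^{inN(x_1-t)}G_n(t,x-te_1),\qquad\widehat{G_n}(t,\xi)=e^{-it(|nNe_1+\xi|-nN-\xi_1)}\widehat{G_n}(\xi).$$
On the support of $\widehat{G_n}$, the function $|nNe_1+\xi|-nN-\xi_1$ and all its derivatives are $O(\langle\xi\rangle^2/N)$. For $|t|\le T$, all Schwartz seminorms of $G_n(t)$, $N\partial_tG_n(t)$ and $R(G_n(t)-G_n)$ are therefore $\lessapprox1$. In particular,
$$|F^+|+N|LF^+|\lessapprox a\langle x-te_1\rangle^{-10}. \tag{6.1}$$
Finally, $F^-(t)=F^+(-t)$.

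### 6.2 The solution near the light ray

Let $v=u-F^\omega$, and let
$$\mathcal D=\{R\le t\le T,\ x_1-t\ge-R/4,\ |x|\le10N\}.$$

**Lemma 6.2.** *On $\mathcal D$, we have $F^\omega=F^++O(N^{-10})$. Moreover, $v$ agrees on $\mathcal D$ with a finite-energy function $\tilde v$ on $[R,T]\times\mathbb R^4$ such that*
$$\|\nabla'\tilde v(t)\|_{L^2}+\|\tilde v(t)\|_{L^4}^2\lessapprox a^3R. \tag{6.2}$$

*Proof. Step 1: Removing the other packets.* Consider the set $\{x_1\ge-R/2,\ |x|\le20N\}$. On it, the other summands of $f_0^\omega$ and the discarded sums are $O(N^{-20})$ in every Sobolev norm. We multiply them by a cutoff that is supported in this set and equals one on $\{x_1\ge-R/3,\ |x|\le15N\}$. By finite speed of propagation, this changes neither $u$ nor $F^\omega$ on $\mathcal D$.

We have $R\|F^\pm\|_{L^\infty}\ll1$. By (2.4), the modified solution differs from $F^++F^-$ at time $R$ by a function of energy $\lessapprox a^6R^2$.

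At time $R$, the wave $F^-$ is $O(N^{-20})$ in every Sobolev norm on $\{x_1\ge R/2\}$. We multiply its data at this time by a cutoff that is supported in this half-space and equals one on $\{x_1\ge2R/3\}$. Again, nothing changes on $\mathcal D$.

We have thus found a solution $F^++y$ of (1.1) and a free wave $e$ such that
$$u=F^++y,\qquad F^\omega=F^++e\qquad\text{on }\mathcal D.$$
They satisfy $E[y](R)\lessapprox a^6R^2$ and $\|e\|_{L^\infty}+\|\partial e\|_{L^2}\lesssim N^{-10}$. We set $\tilde v=y-e$, so it suffices to prove (6.2) for $y$.

*Step 2: Energy minus momentum.* We define
$$E_L=\int\tfrac12|Ly|^2+\tfrac12|\nabla'y|^2+\tfrac14y^4\,dx,\qquad\Pi=F^+y^3+\tfrac32(F^+)^2y^2+(F^+)^3y.$$
Since $\Box y=y^3+\partial_y\Pi$, we have $\frac d{dt}E_L=-\int\partial_y\Pi\,Ly$. Consequently,
$$\frac d{dt}\Big(E_L+\int\Pi\,dx\Big)=\int LF^+\big(y^3+3F^+y^2+3(F^+)^2y\big)dx.$$
Hardy's inequality in $x'\in\mathbb R^3$ and the bound $|y|^3\le y^2+y^4$ give
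$$\int\langle x-te_1\rangle^{-10}(y^2+|y|^3)\lesssim E_L,\qquad\int\langle x-te_1\rangle^{-10}|y|\lesssim E_L^{1/2}.$$
By (6.1) and $T\le N$, the supremum $E_L^*$ of $E_L$ over $[R,T]$ satisfies
$$E_L^*\lessapprox a^6R^2+aE_L^*+a^3(E_L^*)^{1/2}.$$
Hence $E_L^*\lessapprox a^6R^2$. ∎

### 6.3 Lower bounds

Let $W=W_0(x-te_1)$, where $W_0\in C_c^\infty$ is chosen so that $W$ is supported in $\mathcal D$ for $t\in[R,T]$. Since $LW=0$ and $L\underline Lv=\Delta'v-u^3$, we have
$$\int_R^T\!\!\int u^3W\,dx\,dt=\int_R^T\!\!\int v\,\Delta'W\,dx\,dt-\Big[\int\underline Lv\,W\,dx\Big]_{t=R}^{t=T}. \tag{6.3}$$
Both test functions below satisfy $|W|\lessapprox1$ and have supports of measure $O(N^2)$. Lemma 6.2, (6.1) and Hardy's inequality then give
$$\Big|\int\big(u^3-(F^+)^3\big)W\,dx\Big|\lessapprox a^5R+\int|v|^3|W|\,dx. \tag{6.4}$$

*Proof of Theorem 1.4(1).* Suppose that $v$ is bounded in $\mathcal H^1$. We take
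$$W_0=e^{-iNx_1}\overline{G_1}\,\chi(x/R),$$
where $\chi$ is supported in $\{|x|\le1/4\}$ and equals one near the origin. An integration by parts in $x_1$ shows that $|\int v\Delta'W|\lessapprox N^{-1}$. The right-hand side of (6.3) is therefore $\lessapprox1$.

We now expand $(F^+)^3$. The oscillating terms are negligible, and we find
$$\int(F^+)^3W\,dx=\frac{3a^3}{64}\Big(\int\big(|G_1|^4+2|G_1G_2|^2\big)dx+O(R^{-1/2})\Big).$$
Since $c\le|Y|\lesssim\|G_1\|_{L^4}^2\|G_2\|_{L^2}$, we have $1\lessapprox\int|G_1|^4$. By (6.2) and Hardy's inequality, $\int|v|^3|W|\lessapprox a^6R^2$. Thus the error (6.4) is smaller than the main term by a power of $N$.

It now follows from (6.3) that $a^3T=N^{1-3s_1-\vartheta}\lessapprox1$. Since $s_1<1/3$ and $\vartheta$ is small, this fails for large $j$. ∎

*Proof of Theorem 1.4(2).* Suppose that $v$ is bounded in $\mathcal H^\tau$ for some $\tau\in(0,1]$. We allow $\vartheta$ to depend on $\tau$. We take
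$$W_0=h(x_1)\,\chi(x'/N^{1/2}),$$
where $h$ is the function from Lemma 6.1, and $\chi\in C_c^\infty(\mathbb R^3)$ equals one near the origin.

We have $\|W_0\|_{H^1}\lesssim N^{3/4}$. Since $\int h=0$, the function $\Delta'W_0$ is the $x_1$-derivative of a function whose $H^1$-norm is $O(N^{-1/4})$. The right-hand side of (6.3) is therefore $O(N^{3/4})$. On the other hand, the non-oscillating part of $(F^+)^3$ gives
$$\int(F^+)^3W\,dx=\frac{3a^3}{32}\big(Y+O(R^{-1/2})\big).$$

We claim that $\int|v|^3|W|=o(a^3)$, uniformly for $t\in[R,T]$. Let $v_*$ be the convolution of $v$ with a compactly supported mollifier of width $a^{1/2}$. The bound in $\mathcal H^\tau$ implies that
$$\|\nabla v_*\|_{L^2}\lesssim a^{-1/2},\qquad\|v-v_*\|_{L^2}\lesssim a^{\tau/2}.$$
By Hölder's inequality and (6.2),
$$\int|v-v_*|^3|W|\lesssim\|v-v_*\|_{L^2}\|\tilde v\|_{L^4}^2\lessapprox a^{3+\tau/2}R.$$

Next, let $U=\chi_1(x/N)v_*$, where $\chi_1=1$ on $\{|x|\le2\}$ and $\chi_1$ is supported in $\{|x|\le5\}$. Hardy's inequality in $\mathbb R^4$ gives $\|\partial_1U\|_{L^2}\lesssim a^{-1/2}$. On the half-space $\{x_1-t\ge-R/8\}$, we may replace $v$ by $\tilde v$ in the definition of $U$. By (6.2) and Hardy's inequality in $\mathbb R^3$, the $L^2$-norm of $\nabla'U$ on this half-space is $\lessapprox a^3R$. For every $x_1\ge t-R/8$, it follows that
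$$\|U(x_1,\cdot)\|_{L^3(\mathbb R^3)}^2\lesssim\|U(x_1,\cdot)\|_{\dot H^{1/2}(\mathbb R^3)}^2\le2\int_{x_1}^\infty\|\partial_1U\|_{L^2_{x'}}\|\nabla'U\|_{L^2_{x'}}\lessapprox a^{5/2}R.$$
Hence $\int|v_*|^3|W|\lessapprox a^{15/4}R^{3/2}$. For small $\vartheta$, this proves the claim.

From (6.3), (6.4) and $|Y|\ge c$, we conclude that $a^3T=N^{1-3s_1-\vartheta}\lesssim N^{3/4}$. Since $s_1<1/12$ and $\vartheta$ is small, this fails for large $j$. The statements about $u$ follow because the $\mathcal H^\tau$-norm of $F^\omega$ is finite and constant in time for $\tau\le s$. ∎
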